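\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conventions}[theorem]{Conventions}
\numberwithin{equation}{subsection}

\newcommand{\on}{\operatorname}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bt}{\mathbf{t}}
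\newcommand{\ii}{\mathbf{1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pt}{\mathrm{pt}}

\title{A Higher Genus Mirror Theorem for the Mirror Quintic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lee and Shoemaker matched the genus zero Gromov--Witten theory of the mirror quintic orbifold with the periods of a pencil of quintics. We prove a mirror theorem in every genus and in all $101$ K\"ahler parameters. The Gromov--Witten potentials are expansions of algebraic amplitudes defined over the whole space of smooth quintic threefolds. These amplitudes satisfy the BCOV Feynman rule and have the conifold gap along the discriminant. The holomorphic ambiguity in genus $g$ is then an $SL_5$-invariant polynomial of degree $2g-2$ in the coefficients of a quintic. In particular the $B$ model alone determines the $A$ model through genus three.
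\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Mirror Theorem in genus zero}

Let $M\subset\PP^4$ be the Fermat quintic and $\cW=[M/\bar G]$, $\bar G\cong(\ZZ/5\ZZ)^3$, its Greene--Plesser mirror. The K\"ahler moduli space of $\cW$ has dimension $101$. One direction is the hyperplane class and the others come from twisted sectors. They should correspond to the $101$ moduli of a quintic threefold.

Lee and Shoemaker \cite{LS} identified the Dubrovin connection of $\cW$ along the hyperplane direction with the Gauss--Manin connection, of rank $204$, of the pencil $\sum x_i^5=\psi x_0\cdots x_4$. Iritani's theorem on Batyrev pairs \cite{Ir} covers all directions.

\begin{theorem}[$=$ Theorem~\ref{t:genus0}, \cite{LS,Ir}]
Near the large complex structure limit, the variation of Hodge structure of the family of all quintics is isomorphic to the genus zero $A$ model of $\cW$.
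\end{theorem}

\subsection{Mirror Theorem in all genera}

Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} predicted an extension to every genus. In the formulation of \cite{Wi,ABK}, the genus $g$ amplitude $\cF_g^P$ depends on a smooth quintic form $Q$ and on a Lagrangian complement $P$ to $\sF^2$ in the third cohomology of $\{Q=0\}$. We call a system of such amplitudes a \emph{$B$ model} if it is algebraic, $SL_5$-invariant and regular at every smooth quintic, depends on $P$ through the Feynman rule, and has the conifold gap
\[
 \cF_0^P\sim\tfrac12t^2\log t,\qquad \cF_1^P\sim-\tfrac1{12}\log t,\qquad
 \cF_g^P\sim\frac{B_{2g}}{2g(2g-2)}\,t^{2-2g}.
\]
Here $t$ is the vanishing period at a nodal quintic and $\sim$ means equality up to a holomorphic function. The precise conditions are in Definition~\ref{d:B}. They make no reference to $\cW$.

\begin{theorem}[$=$ Theorem~\ref{t:main}]\label{t:0.2}
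There is a $B$ model of the quintic whose expansion at the large complex structure limit is the Gromov--Witten potential of $\cW$, in every genus and in all $101$ variables.
\end{theorem}

The discriminant is the only boundary divisor of the space of smooth quintic forms. This makes $B$ models very rigid.

\begin{theorem}[$=$ Proposition~\ref{p:unique} and Corollary~\ref{c:main}]
Two $B$ models which agree below genus $g\ge2$ differ in genus $g$ by an $SL_5$-invariant polynomial of degree $2g-2$. Through genus three the $B$ model is unique, so that
\[
 \text{$A$ model of $\cW$ $\equiv$ $B$ model of the quintic}\qquad(g\le3)
\]
with no enumerative input. In genus four the only input needed is the constant term of the potential.
\end{theorem}

In each higher genus finitely many Gromov--Witten invariants fix the invariant polynomial. We do not give a rule on the $B$ side which fixes it, and we do not compare our amplitudes with analytic or categorical constructions of the $B$ model.

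Earlier results of this type mostly concern the opposite direction, from the $A$ model of $M$ to the one-parameter family of mirrors. Genus one is due to Zinger \cite{Zi}, with the $B$ model computed in \cite{FLY}. The polynomial structure and the anomaly equations in all genera are due to Chang--Guo--Li \cite{CGL1,CGL2} and Guo--Janda--Ruan \cite{GJR1}. Chang--Guo--You--Zhang \cite{CGYZ} recently proved the conifold gap for $M$ and other one-parameter models. The all-genus Landau--Ginzburg/Calabi--Yau correspondence is treated in \cite{GJR2} for $M$, and in \cite{LG} for Fermat hypersurfaces and their diagonal quotients. The idea that the amplitudes are regular functions on an enlarged moduli space is developed in \cite{AMSY,CI}. To our knowledge it has not previously been shown that the higher genus potentials of $\cW$ extend over the $101$-dimensional moduli space.

\subsection{Outline of the paper}

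Section~\ref{s:1} reviews the quantization formalism. In Section~\ref{s:2} we localize on an auxiliary orbifold $\cZ$ which contains $\cW$ as a fixed component. This is a variant of the master spaces of \cite{FL,CGL1}. Section~\ref{s:3} treats the $A$ model, and Sections~\ref{s:4} and~\ref{s:5} the periods and the $B$ model.

The main theorem is proved in Section~\ref{s:6}. Localization gives rationality only along the pencils $Q-\psi x_0\cdots x_4$, because the twisted insertions are not bounded by any dimension count. The main new point is that $SL_5$, which acts on the $B$ side, moves this one direction to a spanning set of directions. This forces algebraicity in all variables. The gap then comes from a cancellation against the other fixed component of $\cZ$. For one-parameter models that cancellation was found in \cite{CGYZ}.

\section{Orbifold Gromov--Witten theory and polarizations}\label{s:1}

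\begin{conventions}
We write $H_\cX$ for the even Chen--Ruan cohomology of $\cX$ with complex coefficients. Degrees are complex degrees, and $\deg z=1$. The fractional part of $d$ is $\langle d\rangle$.
\end{conventions}

\subsection{Feynman transforms}

The material here is standard \cite{Gi1,ABK,CI}. Let $(\bH,\omega)$ be a symplectic module over a $\CC$-algebra, and $T$ a Lagrangian summand. Either $\bH$ has finite rank, or it consists of Laurent series in $z$ and $T$ is a lattice. A \emph{polarization} is a Lagrangian complement $\bP$ to $T$. For dual bases $e_i\in T$, $e^i\in\bP$, with $\omega(e^i,e_j)=\delta^i_j$, put $\kappa_\bP=\sum e_i\otimes e^i$. Another polarization $\bP'$ is spanned by vectors $e^i+\sum V^{ij}e_j$. The symmetric tensor
\[
 V=\kappa_{\bP'}-\kappa_{\bP}\in T\widehat\otimes T
\]
is the \emph{propagator} from $\bP$ to $\bP'$. We also view it as a map $\bP\to T$.

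A system of \emph{correlators} is a collection of continuous symmetric $n$-linear forms $C_{g,n}$ on $T$, for $2g-2+n>0$. Put $\cA(y)=\exp\sum\hbar^{g-1}C_{g,n}(y,\dots,y)/n!$. The \emph{Feynman transform} from $\bP$ to $\bP'$ is defined by
\[
 \cA'=\exp\Big(\frac\hbar2\sum V^{ij}\partial_i\partial_j\Big)\cA.
\]
Thus $C'_{g,n}$ is a finite sum over connected stable graphs, with $C$ at the vertices and $V$ on the edges. Feynman transforms compose. A linear function $\omega(e,\cdot)$ is quantized to an operator $\hat e$, which is multiplication if $e\in\bP$ and $-\hbar\partial_e$ if $e\in T$. The Feynman transform intertwines the operators $\hat e$ of the two polarizations.

Let $\cF=\sum\hbar^{g-1}\cF_g$ be a formal function on $\bH/\bP\cong T$. The graph of $d\cF_0$ is a Lagrangian in $\bH$. At a point $f$ of it, the derivatives of the $\cF_g$ are correlators on the tangent space $T_f\cong\bH/\bP$.

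\begin{lemma}\label{l:move}
If $e^{\cF'}=\exp(\frac\hbar2\sum V^{ij}\partial_i\partial_j)e^{\cF}$, then $\cF'$ defines the same Lagrangian. At each point $f$ the correlators of $\cF'$ are the Feynman transform on $T_f$ of those of $\cF$.
\end{lemma}

\begin{proof}
Along the path of propagators $\theta V$ we have
\[
 \partial_\theta\cF=\frac\hbar2\sum V^{ij}(\partial_i\cF\,\partial_j\cF+\partial_i\partial_j\cF).
\]
The genus zero part is the Hamilton--Jacobi equation, which says that the Lagrangian is unchanged. Expand at $f$. The terms containing the linear part of $\cF_0$ account for the motion of the coordinates of $f$. Those containing the quadratic part account for the change of the isomorphism $T_f\cong T$ and of the genus one constant. What remains is the same equation for the stable terms, with $V$ pulled back to $T_f$. This pullback is the derivative of $\kappa$ at $f$.
\end{proof}

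\subsection{Gromov--Witten correlators}\label{s:1.2}

For an orbifold $\cX$ take $\bH=H_\cX((z))$, with
\[
 \langle f,f'\rangle=(f(-z),f'(z))_{CR},\qquad \omega(f,f')=\on{Res}_{z=0}\langle f,f'\rangle\,dz,
\]
and the \emph{standard polarization} $z^{-1}H_\cX[z^{-1}]$. After the dilaton shift by $-z$, the descendant potential defines Givental's Lagrangian cone, and correlators at each of its points $f$. We use the following facts \cite{Gi1,Gi2,Ts}.
\begin{enumerate}
\item[(a)] One has $f\in zT_f\subset T_f$, and the tangent space is constant along $zT_f$. Hence in any polarization $C_{0,n}$ vanishes when $n-2$ of its arguments lie in $zT_f$.
\item[(b)] Multiplication by $e^{u/z}$, for a scalar $u$, preserves the cone and the correlators. This is the string equation.
\item[(c)] Inserting the ancestor class $\bar\psi_i$, pulled back from $\overline M_{g,n}$, amounts to multiplying the $i$-th argument of $C_{g,n}$ by $z$ in $T_f$. This is the Kontsevich--Manin comparison of $\psi_i$ with $\bar\psi_i$.
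\end{enumerate}

\subsection{The point}\label{s:1.3}

Let $F_g^\pt(y)$ be the descendant potentials of a point, in the dilaton-shifted variable $y=\sum y_kz^k$. On $y_0=0$ one has
\[
 C_{0,3}(v,v,v)=-v_0^3/y_1,\qquad F_1^\pt=-\tfrac1{24}\log(-y_1).
\]
For $g\ge2$, $F_g^\pt$ is there a polynomial in $y_1^{-1},y_2,y_3,\dots$, and
\begin{equation}\label{e:scale}
 F^\pt_g(\alpha\, y(\beta z))=\alpha^{2-2g}\beta^{g-1}F_g^\pt(y).
\end{equation}
We need one special value. It is the top intersection number of the $\kappa$-class studied in \cite{KN}, and we derive it for completeness.

\begin{lemma}\label{l:constant}
Let $y_0=0$ and $y_k=(s^{-1}\partial_s)^k(t/s)$ for $k\ge1$. Then for $g\ge2$,
\[
 F_g^\pt(y)=k_g\,t^{2-2g},\qquad k_g=\frac{(-1)^gB_{2g}}{2g(2g-2)}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:scale} the first formula holds with some constant $k_g$. Put $\mu=\sum_{k\ge0}(-1)^k(2k-1)!!\,z^k$ and $\Phi_g(t,b)=F_g^\pt(t\mu+b)$, near $b=-t$. By the string equation, $v=\partial_b^2\Phi_0$ solves $t(1+2v)^{-1/2}+b=0$, and $e^{v/z}$ moves $t\mu+b$ to the point $y$ with $s=-t/b$. Hence $\Phi_g=k_gt^{2-2g}$ for $g\ge2$, and
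\[
 \Phi_0=\tfrac12t^2\log(-t/b)-\tfrac14b^2-tb-\tfrac34t^2,\qquad \Phi_1=\tfrac1{24}\log(-t^2/b^3).
\]
By Kontsevich's theorem \cite{Ko}, $\tau=\exp\sum\epsilon^{2g-2}F_g^\pt$ is a KdV tau function. Let $\tau_\pm$ be its shifts by $y_k\mapsto y_k\mp\epsilon(2k-1)!!\,\zeta^{-2k-1}$. The two wave functions have Wronskian $2\zeta$, that is,
\[
 \frac{\tau_+\tau_-}{\tau^2}\Big(1+\frac\epsilon{2\zeta}\,\partial_{y_0}\log\frac{\tau_+}{\tau_-}\Big)=1.
\]
On $y_0=0$ each order in $\epsilon$ is polynomial in $\zeta^{-1}$, so we may set $\zeta=\sqrt{-1}$. The shifts become $t\mapsto t\pm\sqrt{-1}\,\epsilon$. The formulas for the $\Phi_g$ show that $\partial_b\log(\tau_+/\tau_-)$ vanishes at $b=-t$. So $\tau_+\tau_-=\tau^2$ there, which reads
\[
 (2-2\cos\epsilon\partial_t)\Big(\frac{2t^2\log t-3t^2}{4\epsilon^2}+\frac{\log t}{12}+\sum_{g\ge2}\epsilon^{2g-2}k_gt^{2-2g}\Big)=\log t.
\]
Now use $x^2/(2-2\cos x)=\sum_g(-1)^{g-1}(2g-1)B_{2g}x^{2g}/(2g)!$.
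\end{proof}

\section{$J$-function of the master space $\cZ$}\label{s:2}

\subsection{The orbifold $\cZ$}

Let $G=\mu_5^5\cap SL_5$, so that $\bar G=G/\mu_5$. We write its elements as $r=(r_0,\dots,r_4)$ with $0\le r_i\le4$. The $121$ elements of age one are the exponents $m$ of the quintic monomials other than the $x_i^5$. We attach a variable $a_m$ to each, and put
\[
 Q_a=\sum_ix_i^5+\sum_ma_mx^m.
\]
The group $\Gamma=\CC^*\cdot G$ acts on all the $x_i^5$ by the same character. Let it act on a new coordinate $u$ by this character, and set
\[
 \cY'=[(\CC^6\setminus0)/\Gamma],\qquad
 \cZ=\{x_0^5+\dots+x_4^5=uv\}\subset\cY'\times\CC.
\]
The sectors of $\cY'$ are indexed by $r\in G$. The orbifold $\cZ$ is smooth of dimension five, and proper over the $v$-line.

Let $\CC^*$ scale $u$ and $v$ inversely, so that the equivariant classes of $x_i,u,v$ are $H,K+\lambda,-\lambda$, where $K=5H$. There are two fixed components. One is $\cW=\{u=v=0\}$, with normal Chern roots $K+\lambda$ and $-\lambda$. The other is $BG=\{x=v=0\}$, where $K=-\lambda$. Every compact one-dimensional orbit closure joins the two.

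We measure degrees of curves by $K$, so that they are integers, and call the Novikov variable $q$. Except in degree counts we set $\lambda=1$. Then $H_\cZ=H_\cW\oplus H_{BG}$. Every class in $H_\cZ$ is restricted from $\cY'$, because $H_\cW$ is ambient \cite[\S3.1]{LS}.

\subsection{$J$-functions}

For rational $d$ put
\[
 [y]_d=\prod_{b\le d,\ \langle b\rangle=\langle d\rangle}(y-bz)\Big/\prod_{b\le0,\ \langle b\rangle=\langle d\rangle}(y-bz).
\]
For integers $d,k_m\ge0$ let $d_i=(d-\sum_mk_mm_i)/5$ and $r_i=5\langle-d_i\rangle$. Define
\begin{gather*}
 I_d=[K]_d\sum_k\ \prod_m\frac{(-a_m/z)^{k_m}}{k_m!}\cdot\frac{\ii_r}{\prod_i[H]_{d_i}},\\
 I^\cW=\sum_{d\ge0}q^dI_d\big|_\cW,\qquad I^\cZ=\sum_{d\ge0}\frac{q^dI_d}{[K+\lambda]_d}\Big|_\cZ.
\end{gather*}
These are the usual extended $I$-functions at $-z$, without the factor $q^{-K/z}$. Accordingly we put $D=zq\partial_q-K$, and $\partial_m=\partial/\partial a_m$.

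The series $I^\cZ$ is homogeneous of degree zero when $\deg q=1$ and $\deg a_m=0$. Therefore
\[
 I^\cZ=1-\tau/z+O(z^{-2}),\qquad\tau=\tau_0+\tau_1K+\sum\tau_m\ii_m,
\]
with $\tau_1,\tau_m\in\CC[[a]]$ and $\tau_m=a_m+O(a^2)$. Let double brackets denote correlators of $\cZ$ with any number of insertions $\tau$. For dual bases $\phi_\mu,\phi^\mu$ put
\[
 S\alpha=\alpha+\sum_\mu\Big\langle\!\!\Big\langle\alpha,\frac{\phi_\mu}{-z-\psi_2}\Big\rangle\!\!\Big\rangle_0\phi^\mu.
\]
The line bundle of class $K$ is nef and pulled back from the coarse space of $\cY'$. The equivariant mirror theorem for toric stacks \cite{CCIT1} and quantum Lefschetz for convex bundles \cite{CCIT2,Ts} therefore give $I^\cZ=S1$.

\begin{lemma}\label{l:poly}
Let $A=\CC[[a]][q]$.
\begin{enumerate}
\item[(i)] The ancestor correlators $\langle\!\langle\alpha_1\bar\psi^{k_1},\dots,\alpha_n\bar\psi^{k_n}\rangle\!\rangle_g$ of $\cZ$ lie in $A$.
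\item[(ii)] The module $S(H_\cZ\otimes A[z])$ is the $A[z]$-span of the images of $I^\cZ$ under monomials in $D$ and the $z\partial_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The correlators do not depend on $\tau_0$, and $\tau_1$ only rescales $q$. The moduli spaces are proper over the $v$-line, so the invariants lie in $\lambda^{-1}\CC[\lambda]$. Since $c_1(\cZ)=K$, an invariant of degree $d$ has degree
\[
 \sum(\deg\alpha_i+k_i-1)+2g-2-d
\]
in $\lambda$, however many classes $\ii_m$ are inserted. This bounds $d$.

(ii) By convexity, $S$ is induced by the corresponding operator of the Euler-twisted theory of $\cY'$, whose quantum product is polynomial in $\lambda$; see \cite[Proposition~2.4]{Ir}. By homogeneity that product is polynomial in $q$. So the derivatives of $I^\cZ$ are images under $S$ of homogeneous classes on $\cY'$ with coefficients in $A[z,\lambda]$. Modulo $(a,q,z,\lambda)$ these classes are, up to sign, the Chen--Ruan monomials in $K$ and the $\ii_m$. Every $r\in G$ is a sum, without carrying, of elements of age one, so these monomials span $H_{\cY'}$ \cite{BCS}. Apply Nakayama's lemma in each degree.
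\end{proof}

Define the Stirling series
\[
 \gamma_\theta(y)=y^{\theta-1/2}\exp\Big(\frac{y\log y-y}z+\sum_{k\ge2}\frac{(-1)^kB_k(\theta)}{k(k-1)}\Big(\frac zy\Big)^{k-1}\Big)
\]
of $(2\pi)^{-1/2}z^{y/z+\theta-1/2}\Gamma(y/z+\theta)$. We expand it about the scalar part $y_0\neq0$ of $y$, and drop the factor $e^{(y_0\log y_0-y_0)/z}$. The functional equation of $\Gamma$ gives
\begin{equation}\label{e:gamma}
 \gamma_{\langle-d\rangle}(y)/[y]_d=\gamma_0(y-dz).
\end{equation}
Let $\Upsilon$ act by $\gamma_0(K+1)\gamma_0(-1)$ on $H_\cW$, and by $\prod_i\gamma_{r_i/5}(-1/5)$ on $\ii_r\in H_{BG}$. From now on each coefficient of $S$ and $I^\cZ$ in $a,q$ is expanded at $z=0$.

\begin{theorem}\label{t:loc}
The point $f=-z\Upsilon I^\cZ$ lies on the cone of $\cW\sqcup BG$, with tangent space $\Upsilon S\,H_\cZ[[z]]$. Transform the correlators at $f$ to the polarization $\Upsilon S\,z^{-1}H_\cZ[z^{-1}]$. For $n\ge1$, their values on the vectors $\Upsilon S\alpha_iz^{k_i}$ are the ancestor correlators of $\cZ$.
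\end{theorem}

\subsection{Proof of Theorem~\ref{t:loc}}

We regroup the virtual localization formula \cite{GP,Liu} in the manner of Givental; compare \cite{CGT}. A fixed stable map has a graph. Its vertices are the connected components of the preimage of $\cW\sqcup BG$, and its edges cover orbit closures. A vertex carries the theory of $\cW\sqcup BG$ twisted by the inverse Euler class of the normal bundle. An edge contributes an even class on a product of a sector of $\cW$ and a sector of $BG$, so it inserts only even classes.

Stabilize the graph, remembering the genera and the $n$ distinguished markings. We obtain a stable graph, and $\bar\psi_i$ restricts to the ancestor class at the vertex carrying the $i$-th leg. The discarded parts are trees of genus zero, of three kinds. We identify their sums by localizing genus zero correlators of $\cZ$ with an insertion $\phi_\mu/(-z-\psi_j)$. If this marking lies on a stable vertex, the contribution has only negative powers of $z$. If it is the end of an edge with tangent weight $w$, the contribution is a power series in $z$. Its factor $1/(w-z)$ is the node-smoothing factor for attaching that edge to a vertex with cotangent class $z$.

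\emph{Trees attached at one point, with no distinguished marking.} Together with $\tau$ they give an insertion $\varepsilon(z)$, which may be repeated at any vertex. By the preceding remark, $-zS1$ has nonnegative part $-z+\varepsilon$, and its negative part is the differential of the twisted genus zero potential there. So $-zS1$ lies on the twisted cone, and the vertices of the stable graph carry the twisted correlators at this point.

\emph{Trees attached at one point, with a distinguished marking $\alpha$.} Together with $\alpha$ itself they insert the nonnegative part of $S\alpha$. In the same way, $S\alpha$ is the tangent vector with this nonnegative part. Since $S\equiv1$ modulo $(a,q)$, the tangent space is $SH_\cZ[[z]]$. By \S\ref{s:1.2}(c), a leg $\alpha\bar\psi^k$ gives the argument $S\alpha z^k$.

\emph{Trees attached at two points.} Their sum is the part with nonnegative powers of both $z$ and $z'$ in
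\[
 \sum_{\mu,\nu}\Big\langle\!\!\Big\langle\frac{\phi_\mu}{-z-\psi_1},\frac{\phi_\nu}{-z'-\psi_2}\Big\rangle\!\!\Big\rangle_0\phi^\mu\otimes\phi^\nu
 =\sum_\mu\frac{S(z)\phi_\mu\otimes S(z')\phi^\mu-\phi_\mu\otimes\phi^\mu}{-z-z'}.
\]
This identity is the usual consequence of the WDVV and string equations. Expand in $z/z'$. The first term on the right is $\kappa$ for the polarization $Sz^{-1}H_\cZ[z^{-1}]$. The second term has only negative powers of $z'$, as does $\kappa$ for the standard polarization. So the edges of the stable graph carry the propagator between these polarizations.

This proves the theorem for the twisted theory, with $\Upsilon$ omitted. Tseng's quantum Riemann--Roch theorem \cite{Ts} says that the twisted descendant potential is, up to a constant factor, the quantization of $\Upsilon^{-1}$ applied to the untwisted one. By Givental's formulas for quantized operators \cite{Gi1} and Lemma~\ref{l:move}, the twisted correlators at a point $f'$ are the untwisted ones at $\Upsilon f'$, transformed to the image under $\Upsilon$ of the standard polarization. The odd cohomology $H^3(\cW)$ is killed by $K$. There $\Upsilon$ is the constant $\gamma_0(1)\gamma_0(-1)$ and contributes no propagator. Composing the two Feynman transforms proves the theorem. \qed

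\subsection{The components of $f$}\label{s:2.4}

By \cite{JK}, the theory of $BG$ is a sum of $625$ copies of the theory of a point. They correspond to an orthonormal basis $e_\rho$ of $H_{BG}$, indexed by the characters $\rho\in\mu_5^5/\mu_5$ of $G$. The $e_\rho$-component of $\ii_r$ is a constant times $\rho(r)$.

Consider $w_a=Q_a/(x_0\cdots x_4)$ on the torus of $\PP^4$, with its invariant volume form $\on{vol}$. The critical points of $w_0$ are the $625$ points $\rho$, and they are nondegenerate. Let $c_\rho(a)$ be the corresponding critical values of $w_a$. These germs are pairwise distinct, since $\partial_mc_\rho(0)=\rho^m/(\rho_0\cdots\rho_4)$. Let $t_\rho(p)$ be the integral of $\on{vol}/dw_a$ over the vanishing cycle in $\{w_a=p\}$. It is holomorphic near $p=c_\rho$, with a simple zero there. Put
\[
 \varphi(p)=\log(qp)-qp+1.
\]

\begin{proposition}\label{p:components}
The $\cW$-component of $f$ is
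\begin{equation}\label{e:fW}
 f_\cW=\gamma_0(-1)\,\gamma_0(1-D)\,(-zI^\cW).
\end{equation}
The $e_\rho$-component is $e^{u_\rho/z}y^\rho$, where $u_\rho=\log(c_\rho/c_\rho(0))-qc_\rho$ and, for a constant $b_\rho\ne0$,
\begin{equation}\label{e:y}
 y^\rho=\frac{b_\rho\gamma_0(-1)}z\int_{c_\rho}e^{(\varphi(p)-\varphi(c_\rho))/z}\,t_\rho(p)\,dp.
\end{equation}
The integral denotes its expansion at the endpoint $c_\rho$, obtained by integrating by parts.
\end{proposition}

\begin{proof}
The first formula follows from \eqref{e:gamma}. For the second it suffices by symmetry to take $\rho=1$. By \eqref{e:gamma}, this component of $\Upsilon I^\cZ$ is a constant times
\[
 \sum_{d,k}\frac{q^d[-1]_d}{(-z)^dd!}\prod_m\frac{(-a_m/z)^{k_m}}{k_m!}\prod_i\gamma_0(-\tfrac15-d_iz).
\]
We read it, coefficientwise in $a$ and $q$, as an asymptotic expansion for $\nu=-1/z\to+\infty$. We have $[-1]_d=z^d\Gamma(\nu)/\Gamma(\nu-d)$, and
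\begin{align*}
 \sum_k\prod_m\frac{(-a_m)^{k_m}}{k_m!}\prod_i\Gamma(\tfrac\nu5-d_i)
 &=5^5\int_{\mathbb R_+^5}e^{-Q_a}(x_0\cdots x_4)^{\nu-d}\prod_i\frac{dx_i}{x_i}\\
 &=5^4\,\Gamma(\nu-d)\int_{\mathbb R_+^4}w_a^{d-\nu}\on{vol}.
\end{align*}
Summing over $d$ gives a constant times $\gamma_0(-1)z^{-2}\int e^{(\log(w_a/5)-qw_a)/z}\on{vol}$. The function $w_0$ has its unique minimum $5$ at $\rho=1$. Integrating first over the level sets of $w_a$ gives \eqref{e:y}.
\end{proof}

In particular $y^\rho\in z\,A[(1-qc_\rho)^{-1}][[z]]$, and its coefficient of $z$ is $(1-qc_\rho)^{-2}$ times a unit of $\CC[[a]]$.

\section{$A$ model of the mirror quintic $\cW$}\label{s:3}

\subsection{The amplitudes}\label{s:3.1}

Let $H^{(j)}\subset H_\cW$ be the part of degree $j$, and put
\[
 E=zH^{(0)}\oplus H^{(1)}\oplus z^{-1}H^{(2)}\oplus z^{-2}H^{(3)},\qquad P_\infty=z^{-1}H^{(2)}\oplus z^{-2}H^{(3)}.
\]
Then $E$ is symplectic of dimension $204$, and $H_\cW((z))=E((z))$ with $\omega(ez^j,e'z^k)=(-1)^j\delta_{j+k,0}\,\omega(e,e')$.

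For $\bt\in H^{(1)}\cong\CC^{101}$ let $F_g(\bt)=\sum_{n,d}\langle\bt,\dots,\bt\rangle^\cW_{g,n,d}/n!$. By the divisor equation this is a power series in the twisted coordinates and in the exponential of the coefficient of $K$, plus a polynomial when $g\le1$. At the point $X^0(-z+\bt)$ of $E/P_\infty$ define
\[
 \cF_g^A=(X^0)^{2-2g}F_g(\bt)\quad(g\ne1),\qquad \cF_1^A=F_1(\bt)-\Big(\frac\chi{24}-1\Big)\log X^0,
\]
where $\chi=200$ is the orbifold Euler number of $\cW$. By the dilaton equation, $\exp\cF^A$ is $X^0$ times the restriction of the total descendant potential.

We work over $\Lambda=\CC[[a,q]][q^{-1}]$, and use the divisor equation to trade the factor $q^{-K/z}$ for the Novikov variable. The trivial connection on $E$ then becomes $\nabla_m=\partial_m$, $\nabla_q=D/z$. The vector
\[
 \Omega=-qz\,I^\cW\in E\otimes\Lambda
\]
lies on the graph of $d\cF_0^A$ \cite{CCIT2}. Let $\sF^2$ be the tangent space there, $\sF^3$ the span of $\Omega$, and $\sF^1=(\sF^3)^\perp$. The \emph{$A$ model of $\cW$} is the system of $\Lambda$-valued correlators $C^A_{g,n}$ of $\cF^A$ on $\sF^2$.

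\subsection{Descendants in an arbitrary polarization}

Grade $E((z))$ by the power of $z$, with $E$ in degree zero. In what follows $\Omega$ may be replaced by any invertible multiple. The tangent space to the descendant cone at $\Omega$ is
\[
 T_0=\sF^3z^{-1}\oplus\sF^2\oplus\sF^1z\oplus z^2E[[z]].
\]
A \emph{flag}, over any $\Lambda$-algebra, is a Lagrangian complement $P$ to $\sF^2$ together with a vector $\ell\in P$ such that $\omega(\ell,\Omega)=1$. It gives a polarization
\[
 \bP(\ell,P)=z^{-2}E[z^{-1}]\oplus\ell^\perp z^{-1}\oplus P\oplus\on{span}(\ell)z.
\]
The standard polarization comes from a flag $(\ell_\infty,P_\infty)$. Write a vector of $T_0$ as $\sigma\Omega z^{-1}+\sum_{k\ge0}y_kz^k$, and $y_k=X_k+Y_k$ with $X_k\in\sF^2$, $Y_k\in P$. We call $\sigma$ and the $X_k$ the \emph{$X$-coordinates}. Put $X^\ell=\omega(\ell,\Omega+y_0)$.

\begin{lemma}\label{l:flag}
Let $\cG$ be the descendant potential at $\Omega$ transformed to $\bP(\ell,P)$, and let $\cF^P$ be the transform of $\cF^A$ to $P$.
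\begin{enumerate}
\item[(i)] On $\sigma=0$ we have $\cG=\cF^P(y_0)-\log X^\ell$, up to a constant. This and the string equation determine $\cG$.
\item[(ii)] For $g\ge1$, $\cG_g$ is independent of the $Y_k$, while $\cG_0$ is affine linear in them. The derivatives $\partial\cG_0/\partial Y_k$ are power series in $\sigma$. Their coefficients are universal polynomials in the $X_k$, $1/X^\ell$, $\ell$ and $\Omega\bmod P$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the dimension axiom the descendant potential is homogeneous of degree zero, and so is $\cG$. The only coordinate of negative degree is $\sigma$. Hence $\cG|_{\sigma=0}$ depends only on $y_0$.

The string equation is the quantization of $\frac12\omega(f/z,f)$. It holds in every graded polarization, since an operator of nonzero degree has no ordering constant. For a flag it reads
\begin{equation}\label{e:string}
 X^\ell\partial_\sigma\cG+\xi\,\cG=\hbar^{-1}\big(\omega(Y_1,X_0)-\sigma\,\omega(Y_2,\Omega)\big).
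\end{equation}
Here $\xi$ is the vector field $\dot X_k=X_{k+1}$ $(k\ge0)$, $\dot Y_k=Y_{k+1}$ $(k\ge1)$, with $Y_2$ projected to $\sF^1$ along $\ell$. Solving in powers of $\sigma$ proves (ii) and the second assertion of (i).

It remains to compute $\cG|_{\sigma=0}$. The polarization $\bP(\ell,P)$ makes sense even if $\ell\notin P$. Let $\cA^{\ell,P}$ be the exponentiated potential in it, and let a bar denote restriction to $\sF^2$. We claim that
\begin{equation}\label{e:ell}
 \hat\ell\,\overline{\cA^{\ell,P_\infty}}=\hat\ell_\infty\,\overline{\cA^{\ell_\infty,P_\infty}}.
\end{equation}
Write $\ell=\ell_\infty+e$ with $e\in\sF^1$, and $\cA=\cA^{\ell_\infty,P_\infty}$. Then $\cA^{\ell,P_\infty}=\exp(-\hbar\partial_\sigma\partial_{ez})\cA$. On $y_2=y_3=\dots=0$, equation \eqref{e:string} says $\hbar\hat\ell_\infty\partial_\sigma\cA=\hat y_1\cA$. So $\cA_k=\overline{\partial_\sigma^k\partial_{ez}^k\cA}$ satisfies $\hbar\hat\ell_\infty\cA_k=k\,\hat e\cA_{k-1}$. The sum
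\[
 (\hat\ell_\infty+\hat e)\sum_k(-\hbar)^k\cA_k/k!
\]
therefore telescopes to $\hat\ell_\infty\cA_0$, proving \eqref{e:ell}.

The right side of \eqref{e:ell} is $\exp\cF^A$, up to a constant. Changing $P_\infty$ to $P$ with $\ell$ fixed is a Feynman transform in $y_0$ alone, and it turns $\hat\ell$ into multiplication by $X^\ell$. This gives (i).
\end{proof}

By \eqref{e:fW},
\begin{equation}\label{e:leading}
 f_\cW\in\Omega'+zE[[z]],\qquad \Omega'=(-1)^{-1/2}q^{-1}\Omega,
\end{equation}
and each coefficient of $f_\cW$ is a polynomial in $\nabla_q$ applied to $\Omega'$. Apply Lemma~\ref{l:flag} at $\Omega'$. By homogeneity, each derivative of $\cG$ on $\sigma=y_0=0$ is a polynomial in the remaining coordinates, and can be evaluated at $f_\cW$. By Lemma~\ref{l:move}, these values are the correlators at $f_\cW$ in the polarization $\bP(\ell,P)$.

\section{Periods of quintic threefolds}\label{s:4}

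\subsection{The Gauss--Manin connection}

Let $\cQ\cong\CC^{126}$ be the space of quintic forms, $\Delta$ the discriminant, and $\cQ^\circ=\{\Delta\ne0\}$. Let $\sH\to\cQ^\circ$ be the algebraic bundle with fibers $H^3(\{Q=0\})$. It has a Gauss--Manin connection $\nabla$, a Hodge filtration $\sF^\bullet$, and an $SL_5$-invariant section
\[
 \Omega=\on{Res}\frac{\Omega_0}Q,\qquad\Omega_0=\sum(-1)^ix_i\,dx_0\cdots\widehat{dx_i}\cdots dx_4.
\]
By Griffiths \cite{Gr}, the derivatives of $\Omega$ of order at most $k$ span $\sF^{3-k}$. The map $\nabla\Omega:T\cQ^\circ\to\sF^2$ is onto, with kernel $\mathfrak{sl}_5\cdot Q$. In a flat trivialization, $\Omega$ sweeps out a Lagrangian cone with tangent spaces $\sF^2$.

Consider the family
\begin{equation}\label{e:family}
 Q=Q_a-\psi\,x_0\cdots x_4,\qquad\psi=q^{-1}.
\end{equation}
Its translates by the diagonal torus fill an open subset of $\cQ$. For small $a$ its members are smooth along the coordinate hyperplanes, so the singular members are those with $\psi=c_\rho(a)$. Thus $\Delta$ is a unit of $\CC[[a]]$ times a product of powers of the $\psi-c_\rho$. Put
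\[
 B=\CC[[a]][q^{\pm1},\Delta^{-1}]\subset\Lambda.
\]

\begin{theorem}[{\cite[\S6]{Ir}}]\label{t:genus0}
Over the family \eqref{e:family} there is an isomorphism $\sH\otimes\Lambda\cong E\otimes\Lambda$ which identifies $\nabla$, $\sF^\bullet$ and $\Omega$ with the objects of the same names in \S\ref{s:3.1}. It takes a constant multiple of the intersection form to $\omega$.
\end{theorem}

We denote this multiple of the intersection form by $\omega$ on all of $\cQ^\circ$.

\subsection{Polarizations}\label{s:4.2}

Let $\cT\to\cQ^\circ$ be the bundle of Lagrangian complements to $\sF^2$. It is a torsor under $\on{Sym}^2\sF^2$. Since $\cQ^\circ$ is affine and $GL_5$ is reductive, it has a $GL_5$-equivariant algebraic section $P^{\mathrm{alg}}$, which we fix.

Let $Q_*$ be a quintic whose singularities are nodes, and let $N$ be the span of its vanishing cycles in a nearby fiber of $\sH$. By Picard--Lefschetz, the periods $\omega(e,\Omega)$ with $e\in N^\perp$ are holomorphic at $Q_*$. A flat Lagrangian $P\supset N$ is \emph{adapted} at $Q_*$ if $X=\Omega\bmod P$ is a submersion from a neighborhood of $Q_*$ to $\sH/P\cong\CC^{102}$.

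\begin{lemma}\label{l:adapted}
Adapted Lagrangians exist.
\end{lemma}

\begin{proof}
The limit mixed Hodge structure has weight filtration $N\subset N^\perp$. The piece $N$ has type $(1,1)$, the piece $\sH/N^\perp$ has type $(2,2)$, and $\sF^2_{\lim}$ induces a Lagrangian in $N^\perp/N$. Choose $P/N$ complementary to it. Then $\sF^2_{\lim}$ maps onto $\sH/P$.

Up to a Tate twist, $\sH/N\cong H_3(\{Q_*=0\})\cong H^4(U)$, where $U=\PP^4\setminus\{Q_*=0\}$. The image of $\sF^2_{\lim}$ is $F^3H^4(U)$. The first derivatives of $\Omega\bmod N$ at $Q_*$ are the classes of $R\,\Omega_0/Q_*^2$, $R\in\cQ$. By Saito \cite{Sa}, the Hodge and pole order filtrations on meromorphic functions agree for pole orders up to the minimal exponent of the divisor, which is $2$ for a threefold node. With Bott vanishing, this shows that these classes span $F^3H^4(U)$.
\end{proof}

\section{$B$ model of the quintic}\label{s:5}

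\subsection{Definition}

\begin{definition}\label{d:B}
A \emph{$B$ model} is a system of correlators $C_{g,n}(Q,P)$ on $\sF^2$, regular on the variety $\cT$ and $SL_5$-invariant, with the following properties.
\begin{enumerate}
\item[(B1)] For fixed $Q$, the correlators at two complements $P$ and $P'$ are related by the Feynman transform.
\item[(B2)] For a flat local family $P$, the $C_{g,n}$ are the derivatives of functions $\cF_g^P$ of $X=\Omega\bmod P$, and $\cF_0^P$ generates the cone swept out by $\Omega$. Moreover $C_{g,n}(cQ,P)=c^{2g-2+n}C_{g,n}(Q,P)$.
\item[(B3)] Let $Q_*$ have a single node and let $P$ be adapted there. Let $t$ be the multiple of the vanishing period for which $\cF_0^P-\frac12t^2\log t$ is holomorphic. Then
\[
 \cF_1^P+\tfrac1{12}\log t\qquad\text{and}\qquad\cF_g^P-\frac{B_{2g}}{2g(2g-2)}\,t^{2-2g}\quad(g\ge2)
\]
are holomorphic at $Q_*$.
\end{enumerate}
\end{definition}

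\begin{remark}
Taking $P=\overline{\sF^2}$ gives single-valued real analytic amplitudes on $\cQ^\circ$. For these, the infinitesimal form of (B1) is the holomorphic anomaly equation \cite{Wi,ABK}.
\end{remark}

\subsection{The holomorphic ambiguity}

Contract the constant volume form of $\cQ$ with a basis of $\mathfrak{sl}_5$. This gives a $102$-form, and $dX^0\wedge\dots\wedge dX^{101}$ is a multiple of it. Call the ratio $\on{Jac}^P$.

\begin{proposition}\label{p:unique}
\begin{enumerate}
\item[(i)] In any $B$ model, up to a constant,
\[
 \cF_1^P=-\tfrac12\log\on{Jac}^P-\tfrac1{12}\log\Delta.
\]
\item[(ii)] If two $B$ models agree below genus $g\ge2$, the difference of their $C_{g,0}$ is an $SL_5$-invariant polynomial of degree $2g-2$ on $\cQ$.
\item[(iii)] Such a polynomial is zero if $g\le3$. If $g=4$ it is determined by its value at $x_0\cdots x_4$.
\end{enumerate}
\end{proposition}

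\begin{proof}
(i) In genus one the Feynman rule says that $\cF_1^{P'}=\cF_1^P-\frac12\log\det(\partial X'/\partial X)$, up to a constant. So $d(\cF_1^P+\frac12\log\on{Jac}^P+\frac1{12}\log\Delta)$ is a one-form on $\cQ^\circ$, independent of $P$. By (B3) it extends over the general point of the discriminant, hence over $\cQ$. It is invariant under scaling, so it vanishes.

(ii) By (B1) the difference is independent of $P$. By (B3) it has no pole along the discriminant. Its degree is given by (B2).

(iii) By the first fundamental theorem, invariants of degree $k$ are spanned by complete contractions of $k$ copies of $Q$ with $k$ copies of the determinant tensor. Each determinant must meet five different copies of $Q$. This is impossible for $k<5$. For $k=6$ there is a single pattern, in which each determinant omits a different copy. Its value at $x_0\cdots x_4$ is a nonzero multiple of the sum, over Latin squares of order six with a fixed constant diagonal, of the product of the column signs. Permuting rows preserves this product, so the condition on the diagonal may be dropped. The resulting sum is nonzero, by the Alon--Tarsi conjecture in order six \cite{Dr} in its equivalent form for column signs \cite{HR}.
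\end{proof}

\begin{remark}
Since $\on{Jac}^P$ has degree $-228$ in $Q$ and $\Delta$ has degree $1280$, part (i) gives $e^{\cF_1}$ the degree $114-1280/12=22/3$. This agrees with $\chi/24-1$ for $\chi=200$, as the Mirror Theorem requires.
\end{remark}

\section{Mirror Theorem in all genera}\label{s:6}

\begin{theorem}\label{t:main}
There is a $B$ model such that, under the isomorphism of Theorem~\ref{t:genus0},
\[
 C_{g,n}(Q_a-\psi x_0\cdots x_4,\,P_\infty)=C^A_{g,n}
\]
for all $g$ and $n$. In particular $\cF_g^{P_\infty}=(X^0)^{2-2g}F_g(\bt)$ for $g\ge2$, where $\bt$ is the mirror map.
\end{theorem}

\begin{corollary}\label{c:main}
The series $F_g(\bt)$ converge on a common neighborhood of the large radius limit. For $g\le3$ they are the expansions of the unique $B$ model amplitudes. For $g\ge4$, $F_g$ is determined by the lower genera, Definition~\ref{d:B}, and the finitely many genus $g$ invariants of degree $d$ with $n$ twisted insertions, $n\le d\le2g-2$. For $g=4$ the invariant with $n=d=0$ suffices.
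\end{corollary}

We prove rationality in $\psi$ in \S\ref{s:6.1}, algebraicity on $\cQ^\circ$ in \S\ref{s:6.2}, and the gap in \S\ref{s:6.3}. The corollary is deduced in \S\ref{s:6.4}.

\subsection{Rationality along the pencil}\label{s:6.1}

Compose $\Upsilon S$ with multiplication by $e^{-u_\rho/z}$ on each $e_\rho$. By \S\ref{s:1.2}(b) this does not affect Theorem~\ref{t:loc}. We obtain an isometry
\[
 \Pi:H_\cZ((z))\longrightarrow\bH:=\sH((z))\oplus\bigoplus_\rho\CC((z))e_\rho
\]
over $\Lambda$, and now write $f=\Pi(-z)=f_\cW+\sum y^\rho e_\rho$. The operator $D$ acts by $z\nabla_q$ on the first summand and by $zq\partial_q+1-qc_\rho$ on the others.

By \eqref{e:leading} and \eqref{e:y}, $f$ and its derivatives have coefficients in $B$. So has $\Pi$, by Lemma~\ref{l:poly}(ii), and so has its inverse, which is its adjoint. Hence
\[
 T=\Pi\,H_\cZ[[z]],\qquad\bP_\cZ=\Pi\,z^{-1}H_\cZ[z^{-1}]
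\]
are defined over $B$. We regard the ancestor correlators of $\cZ$ as correlators on $T$ in the polarization $\bP_\cZ$.

\begin{proposition}\label{p:compare}
For every Lagrangian complement $P$ over $B$, the transform of $C^A$ to $P$ takes values in $B$. For a flag $(\ell,P)$ at $\Omega'$ over any $B$-algebra, put
\[
 \bP_{\mathrm{loc}}=\bP(\ell,P)\oplus\bigoplus_\rho z^{-1}\CC[z^{-1}]e_\rho.
\]
For $n\ge1$, the transform of the correlators of $\cZ$ to $\bP_{\mathrm{loc}}$ is the direct sum of the correlators of $\cG$ at $f_\cW$ and those of a point at the $y^\rho$.
\end{proposition}

\begin{proof}
Take first a flag over $B$. Any complement $P$ extends to one. For each multi-index $\alpha$, the vector $z^{|\alpha|-1}\nabla^\alpha f_\cW$ lies in $T$. By Griffiths' theorem the leading terms of these vectors generate $T_0$. So $\bP_{\mathrm{loc}}$ is complementary to $T$ over $B$, and the propagator from $\bP_\cZ$ has coefficients in $B$. By Lemma~\ref{l:poly}(i) the transformed correlators lie in $B$. By Theorem~\ref{t:loc} they are the stated direct sum.

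Evaluate them on $f_\cW$ and the $\nabla_mf_\cW$. These vectors lie in $\sH[[z]]$, and their leading terms span $\sF^2$. By Lemma~\ref{l:flag}(i), the correlators of $\cF^P$ with $n\ge1$ lie in $B$. Those with $n=0$ follow by Euler's identity.

Flags form an affine bundle over $\on{Spec}B$, whose coordinate ring $B'$ embeds in $B'\otimes_B\Lambda$. For the universal flag both sides of the second assertion are now defined over $B'$, and they agree over $B'\otimes_B\Lambda$. The general case follows by specialization.
\end{proof}

\subsection{From the pencil to all quintics}\label{s:6.2}

\begin{lemma}\label{l:spread}
Let $\Theta$ be a formal power series at a point of $\cQ$, with values in a finite-dimensional representation of $SL_5$. Suppose that $\Theta$ is $\mathfrak{sl}_5$-equivariant, and that $\partial_v^k\Theta=0$ for some $k$ and some nonzero $v\in\cQ$. Then $\Theta$ is a polynomial.
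\end{lemma}

\begin{proof}
The constant coefficient operators which kill $\Theta$ form an ideal in $\on{Sym}\cQ$. The span of the components of $\Theta$ is preserved by the vector fields of $\mathfrak{sl}_5$. So the ideal is stable under $\mathfrak{sl}_5$, hence under $SL_5$. As $\cQ$ is irreducible, it has a basis of translates $v_j$ of $v$. Then $\partial_{v_j}^k\Theta=0$ for all $j$.
\end{proof}

Let $C^{\mathrm{alg}}$ be the transform of $C^A$ to $P^{\mathrm{alg}}$. Define $\Theta\in\Lambda\otimes\on{Sym}^n\cQ^*$ by
\[
 \Theta(v_1,\dots,v_n)=C^{\mathrm{alg}}_{g,n}(\nabla_{v_1}\Omega,\dots,\nabla_{v_n}\Omega).
\]
By Proposition~\ref{p:compare}, for some $j$ the components of $\Delta^j\Theta$ lie in $\CC[[a]][\psi^{\pm1}]$. Let $\ii=(1,1,1,1,1)$. The correlators $C^A$ are functions of the periods of $Q$, and $Q$ depends on $\psi$ and $a_\ii$ only through $\psi-a_\ii$. So $\partial_\psi+\partial_\ii$ kills $\Delta^j\Theta$. Looking at the lowest power of $\psi$, we see that no negative power occurs.

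Set $a_\ii=0$. Rescale the $x_i$ so as to let the coefficients $b_i$ of $x_i^5$ vary formally near $1$, using homogeneity for the resulting factor in $\Omega$. Then $\Delta^j\Theta$ has components in $\CC[[b-1,a]][\psi]$. This is a subring of the completed local ring of $\cQ$ at the Fermat quintic. The periods are killed by $\mathfrak{sl}_5$, the Lagrangian $P_\infty$ is flat, and $P^{\mathrm{alg}}$ is equivariant. Hence $\Delta^j\Theta$ is $\mathfrak{sl}_5$-equivariant. It is killed by a power of $\partial_\psi$. By Lemma~\ref{l:spread}, with $v=x_0\cdots x_4$, it is a polynomial on $\cQ$.

Thus $C^{\mathrm{alg}}_{g,n}$ is the expansion of a regular invariant form on $\sF^2$ over $\cQ^\circ$. Extend it to $\cT$ by Feynman transforms. Then (B1) holds, and the value at $P_\infty$ is $C^A$. Condition (B2) amounts to algebraic identities on $\cT$: homogeneity, the equality of $C_{0,3}$ with the Yukawa coupling, and the statement that the Gauss--Manin derivative of $C_{g,n}$ is $C_{g,n+1}$. By Theorem~\ref{t:genus0} and Lemma~\ref{l:move} they hold over our formal family, which is Zariski dense. So they hold everywhere.

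\subsection{The conifold gap}\label{s:6.3}

The quintic $Q_*$ with $a=0$, $\psi=5$ has $125$ nodes. We work along the branch $\psi=c$ of the discriminant, where $c=c_1(a)$. Let
\[
 O=\big(\on{Frac}\CC[[a]]\big)[[\psi-c]],\qquad L=\on{Frac}O.
\]
Then $A\subset O$ and $B\subset L$, and $1-qc_\rho$ is a unit of $O$ for $\rho\ne1$. Congruences below are modulo $O$, and a dot denotes $q\partial_q$.

Choose $P$ adapted at $Q_*$. Its flat sections are single-valued near $Q_*$. By the regularity of $\nabla$ they are meromorphic, so $P$ is defined over $L$. They give dual lattices $P_O\subset P$ and $(\sH/P)_O$. Since $X$ is a submersion, $\Omega'$ and the $\nabla_m\Omega'$ generate $(\sH/P)_O$, and there is $\ell\in P_O$ with $\omega(\ell,\Omega')=1$.

Let $C$ denote the direct sum of correlators in Proposition~\ref{p:compare} for this flag. Put $T_O=\Pi(H_\cZ\otimes O[[z]])$. It is stable under $D$. By Lemma~\ref{l:poly}(i), the transform of $C$ to any polarization of $T_O$ in $T_O[z^{-1}]$ is $O$-valued on $T_O$.

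\subsubsection{A regular polarization}

Let $J=T\cap P((z))$. Because $\cG_0$ is affine linear in the $Y_k$, the space $J$ consists of the tangent vectors in the $Y$-directions.

\begin{claim}\label{c:frame}
There is a polarization $\bP'$ of $T_O$ such that the propagator $V$ from $\bP_{\mathrm{loc}}$ to $\bP'$ lies in $J\widehat\otimes T+T\widehat\otimes J$. Moreover $V$ maps $\bP_{\mathrm{loc}}\cap P_O((z))$ into $P_O((z))$.
\end{claim}

\begin{proof}
Consider the projection $\bH\to(\sH/P)((z))$. By Lemma~\ref{l:poly}(ii) it maps $T_O$ into $(\sH/P)_O((z))$. Choose $101$ indices $m$ such that $\Omega'$ and the $\nabla_m\Omega'$ form a basis of $(\sH/P)_O$. The images of $f/z$ and of these $\nabla_mf$ form a basis of $(\sH/P)_O((z))$ over $O((z))$. They also form a basis over $L[[z]]$ of the image of $T$, since that image is parametrized by the $X$-coordinates. Hence they form a basis of the image of $T_O$ over $O[[z]]$.

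Let $j_I\in P_O((z))$ be the dual basis for $\langle\,,\rangle$. As $T_O$ is self-dual, the $j_I$ lie in $T_O$ and span an isotropic direct summand $J_O$. They span $J$ over $L[[z]]$. Likewise $e_\rho\in T_O$ for $\rho\ne1$, because $y^\rho$ and its derivatives have coefficients in $O$.

Take the orthogonal of $J_O$ and these $e_\rho$ in $T_O$, modulo $J_O$. It is unimodular of rank one and stable under $D$. Its $e_1$-component identifies it with $\eta(z)O[[z]]$, where $\eta\in L[[z]]$ and $\eta(z)\eta(-z)$ is a unit of $O[[z]]$. So $\eta(0)$ is a unit of $O$. Stability under $D$ gives $\dot\eta/\eta\in O[[z]]$. A function with a pole has a derivative with a pole, so $\log(\eta/\eta(0))\in O[[z]]$. Thus there is $e_1'\in T_O$ with $e_1'-e_1\in J$.

The vectors $e_1'$ and $e_\rho$, $\rho\ne1$, are orthonormal. In their orthogonal complement $J_O$ is a Lagrangian summand, so it has an isotropic dual basis there. We obtain a basis of $T_O$ with constant Gram matrix. Let $\bP'$ be its span over $z^{-1}O[z^{-1}]$.

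The annihilator of $J$ in $\bP_{\mathrm{loc}}$ is spanned by $\bP_{\mathrm{loc}}\cap P((z))$ and the $z^{-k}e_\rho$, $k\ge1$. Modulo $\bP'$ each such vector $\xi$ is a combination of the $j_I$ with Laurent series coefficients, and $-V(\xi)$ is the nonnegative part of this combination. Both assertions follow.
\end{proof}

\begin{claim}\label{c:regular}
One has $C_{g,n}(v_1,\dots,v_n)\in O$ in the following cases:
\begin{enumerate}
\item[(i)] $(g,n)=(0,3)$ or $(1,1)$, and $v_i\in T_O$;
\item[(ii)] $g\ge2$, $n\ge1$, and $v_i\in zT_O$.
\end{enumerate}
\end{claim}

\begin{proof}
The transform to $\bP'$ is $O$-valued, so we need only examine the graphs with edges. By Claim~\ref{c:frame} we may assume that each edge has an end labeled by $J$. By Lemma~\ref{l:flag}(ii), such an end must lie at a genus zero vertex of type $\cW$, and no vertex can have two of them. Call these vertices special. There are at least as many special vertices as edges. So either all vertices are special and the genus is at most one, or the graph is a tree with exactly one other vertex.

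In case (ii) the graph is therefore a tree with a special leaf. All but one of the arguments at that leaf lie in $zT$, so it vanishes by \S\ref{s:1.2}(a).

For $(0,3)$ there is no graph with an edge. For $(1,1)$ there is one loop. It is a sum of third derivatives $\partial_Y\partial_X\partial_X\cG_0$ at $f_\cW$, contracted with the $X$-coordinates of $v_1$ and the $XY$-entries of $V$. All of these lie in $O$, by Lemma~\ref{l:flag}(ii) and Claim~\ref{c:frame}.
\end{proof}

\subsubsection{Genus zero and one}

Rescale $t_1(p)$ to the normalization of (B3), and call $b$ the resulting constant in \eqref{e:y}. Let $t$ be the normalized vanishing period of $\Omega'$. Introduce the coordinate $s=qp-1+\cdots$ with $\varphi=-s^2/2$, and let $s_0$ be its value at $p=c$. Both $t$ and $s_0$ are uniformizers of $O$. Write
\[
 \gamma_0(-1)\,t_1(p)\,dp=(s-s_0)\,\beta(s,z)\,ds,\qquad\beta\in O[[s,z]].
\]
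Setting $s=z=0$ gives $\beta(0,0)=-t/s_0$. Integration by parts turns \eqref{e:y} into $y^1=y[\beta]$, where
\begin{equation}\label{e:ybeta}
 y[\beta]=b\sum_{k\ge0}z^k(s^{-1}\partial_s)^k\Big(\big(1-\frac{s_0}s\big)\beta\Big)\Big|_{s=s_0}.
\end{equation}
Its coefficient of $z$ is $y_1=b\,\beta(s_0,0)/s_0^2$.

Apply Claim~\ref{c:regular}(i) to $v=Df/z\in T_O$. The summands with $\rho\ne1$ contribute elements of $O$. The $e_1$-component of $v$ has constant term $(1-qc)y_1=-s_0\dot s_0y_1$. By Lemma~\ref{l:flag}(i) and \S\ref{s:1.3},
\[
 0\equiv C_{0,3}(v,v,v)\equiv\frac{\dot t^3}t+(s_0\dot s_0)^3y_1^2\equiv(1+b^2)\frac{\dot t^3}t.
\]
Hence $b^2=-1$. In genus one we get in the same way
\[
 \dot\cF_1^P\equiv\frac1{24}\frac{\dot y_1}{y_1}\equiv-\frac1{12}\frac{\dot t}t.
\]
The closed form $d(\cF_1^P+\frac1{12}\log t)$ thus has regular normal component. Its tangential components have regular normal derivatives, so they are regular too.

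\subsubsection{Higher genus}

Let $g\ge2$. Claim~\ref{c:regular}(ii) with the single argument $f$, and Euler's identity, give
\begin{equation}\label{e:cancel}
 \cF_g^P(\Omega')\equiv-F_g^\pt(y[\beta]).
\end{equation}
We show that the right side is unchanged modulo $O$ if $\beta$ is replaced by $\beta(0,0)$.

Let $\alpha$ be a polynomial in $z$ and $1-qp$ over $O$, without constant term. On the amplitude in \eqref{e:y}, $D$ acts by $1-qp+zq\partial_q$. So there is an $O$-linear combination $v$ of the vectors $z^iD^jf$, $(i,j)\ne(0,0)$, whose $e_1$-component is $y[\alpha\beta]$. It lies in $zT_O$, and its $\cW$-component lies in $z\sH[[z]]$. By Lemma~\ref{l:flag}(i), $\cW$ contributes nothing to $C_{g,n}(v,\dots,v)$. Claim~\ref{c:regular}(ii) therefore shows that
\begin{equation}\label{e:theta}
 \partial_\theta^n\big|_{\theta=0}\,F_g^\pt\big(y[(1+\theta\alpha)\beta]\big)\in O\qquad(n\ge1).
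\end{equation}

Write $\beta=\sum\beta_{ij}s^iz^j$. In \eqref{e:ybeta} rescale $s$ by $s_0$ and $z$ by $s_0^2$, and use \eqref{e:scale}. We find that $F_g^\pt(y[\beta])$ is $(b\beta_{00}s_0)^{2-2g}$ times a universal power series in the quantities $s_0^{i+2j}\beta_{ij}/\beta_{00}$, $(i,j)\ne(0,0)$. Modulo $O$ only finitely many terms survive, and they involve only $i+2j<2g-2$. In particular $F_g^\pt(y[(1+\theta\alpha)\beta])$ is, modulo $O$, a polynomial in $\theta$. By \eqref{e:theta} it is constant.

Since $1-qp=-s+O(s^2)$, we can choose $\alpha$ so that $(1+\alpha)\beta$ agrees with $\beta_{00}$ in the range $i+2j<2g-2$. Set $\theta=1$. As $\beta_{00}=-t/s_0$, Lemma~\ref{l:constant} and \eqref{e:cancel} give
\[
 \cF_g^P(\Omega')\equiv-k_g\,(bt)^{2-2g}=\frac{B_{2g}}{2g(2g-2)}\,t^{2-2g}.
\]
By homogeneity the same holds with $\Omega$ in place of $\Omega'$.

\subsubsection{Conclusion}

A meromorphic germ at $Q_*$ which lies in $O$ has no pole along $\psi=c$. Using the torus action, (B3) therefore holds on a nonempty open subset of the locus of one-nodal quintics, for one adapted $P$.

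Let $P'$ be another adapted Lagrangian at a one-nodal quintic, with vanishing cycle $\delta$. Both contain $\delta$, so the propagator lies in $\on{Sym}^2(\sF^2\cap\delta^\perp)$. It is holomorphic, because $\sF^2\cap\delta^\perp$ defines a holomorphic family of Lagrangians in $\delta^\perp/\delta$ transverse to $P/\delta$ and $P'/\delta$. It differentiates only along $t=\text{const}$, so every graph with an edge is holomorphic. Thus (B3) for $P$ implies (B3) for $P'$. The one-nodal locus is connected, since $\Delta$ is irreducible, and (B3) extends over it by analytic continuation. This completes the proof of Theorem~\ref{t:main}. \qed

\subsection{Proof of Corollary~\ref{c:main}}\label{s:6.4}

Keep only the $100$ variables $a_m$ whose sectors meet $\cW$. By the formula for $I^\cW$, we have $X^0=q(1+O(a,q))$, and the mirror map from $(q,a)$ to the variables of $F_g$ is tangent to the identity. In particular the $GL_5$-translates of this slice are dense in $\cQ$. The periods and $P_\infty$ are holomorphic for small $a$ and small $q\neq0$, so convergence follows from Theorem~\ref{t:main}. The case $g\le3$ is Proposition~\ref{p:unique}.

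Adding an invariant polynomial $R\ne0$ to $C_{g,0}$ changes $F_g$ by $(X^0)^{2g-2}R(Q)$. On the slice, $q^{2g-2}R(Q)$ is a nonzero combination of monomials $q^da^k$ with $|k|\le d\le2g-2$. Its terms of lowest total degree survive the mirror map, so one of the listed invariants changes. The constant term changes by $R(x_0\cdots x_4)$, which settles $g=4$ by Proposition~\ref{p:unique}(iii). \qed

\end{document}
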